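# Optimal diffusive expansion of the steady neutron transport equation in arbitrary smooth domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wu and Guo proved that, in the unit disk, the solution of the steady neutron transport equation equals a harmonic function plus a geometrically corrected boundary layer, up to $O(\epsilon)$ in $L^\infty$. We prove such an expansion, with the same optimal rate, in every bounded $C^{2,\alpha}$ domain, convex or not, in every dimension $d\ge2$. For smooth boundaries and data we obtain error $O(\epsilon^2)$ in all domains and expansions to all orders in convex domains. We also show that the classical flat Knudsen layer has $L^p$ error $O(\epsilon^{\min(1,3/p)})$, and that this exponent is sharp.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$, $d\ge 2$, be bounded, open and connected, with boundary $\Sigma$ and **inward** unit normal $\nu$. Let $\mathbb S$ be the unit sphere with normalized measure $dw$, and write $\bar u=\int u\,dw$. We study
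$$
\epsilon\, w\cdot\nabla_xu+u-\bar u=0\ \text{ in }\Omega\times\mathbb S,\qquad u(y,w)=g(y,w)\ \text{ for }y\in\Sigma,\ w\cdot\nu(y)>0. \tag{1}
$$

### 1.1. Previous results

Bensoussan, Lions and Papanicolaou [BLP] stated that $u$ is within $O(\epsilon)$, in $L^\infty$, of a harmonic function $U_0$ plus a flat Milne layer. Wu and Guo [WG] disproved this in the disk. They proved the $O(\epsilon)$ estimate there, for $g\in C^3$, with a geometrically corrected layer. The best later results for (1) known to me are as follows.

- **In $L^\infty$.** The construction extends to the annulus [WYG]. In smooth convex domains, Wu obtained the rate $\epsilon^{1/2-}$ for $d=2$ [W1] and $\epsilon^{1/3-}$ for $d=3$ [W2]. Ouyang and Wu [OW] obtained an algebraic rate in convex polygons.
- **In non-convex domains.** Guo and Wu [GW] proved $\|u-U_0\|_{L^2}\le C\epsilon^{1/2}$ in $C^3$ domains of $\mathbb R^3$. They explain why the existing $L^\infty$ method fails without convexity.
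- **In $L^2$, with layers.** The rate recorded in [GW] for the corrected expansion in convex domains is $\epsilon^{5/6-}$. Li, Lu and Sun [LLS] bounded the difference between the classical and corrected interior solutions by $C\epsilon^{2/3}$.

### 1.2. Notation

Throughout, $\Sigma\in C^{2,\alpha}$ for some $0<\alpha<1$, and $g$ is $C^{1,\alpha}$ up to the grazing set $\Gamma_0=\{(y,w):w\cdot\nu(y)=0\}$. We fix an extension $g\in C_c^{1,\alpha}(\mathbb R^d\times\mathbb S)$. The *smooth case* means that $\Sigma$ and this extension are $C^\infty$. The parameter $\epsilon$ is sufficiently small, and constants do not depend on it.

Let $\delta$ be the signed distance to $\Sigma$, positive in $\Omega$. Fix $r_0>0$ such that, near $\{|\delta|\le3r_0\}$, the nearest-point projection $\pi$ is defined and $\delta$ is as smooth as $\Sigma$ [GT, §14.6]. The second fundamental form is $\mathrm{II}(y,w)=-D^2\delta(y)[w,w]$ on $\Gamma_0$. Let $\chi$ be a smooth function of $\delta$, equal to $1$ for $|\delta|\le r_0/2$ and to $0$ for $|\delta|\ge r_0$. For $x\in\Omega$ put
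$$
\eta=\delta(x)/\epsilon,\qquad\text{and, if }\delta(x)\le r_0,\qquad y=\pi(x),\quad \mu=w\cdot\nu(y).
$$
For a function $B$ on $\Sigma\times[0,\infty)$ write $B^\epsilon(x)=\chi(x)B(y,\eta)$. In the smooth case, a *profile* is a Borel function $B$ that is smooth in $y$, with every $y$-derivative (including order zero) $O(e^{-a\eta})$ for every $a<1$.

The backward exit time and exit point are
$$
\tau=\inf\{t>0:x-\epsilon tw\notin\Omega\}\ge\eta,\qquad x_b=x-\epsilon\tau w .
$$
For bounded Borel functions $\rho$ on $\Omega$ define
$$
T\rho=\int_0^\tau e^{-t}\rho(x-\epsilon tw)\,dt,\qquad \mathcal A\rho=e^{-\tau}g(x_b,w)+T\rho,\qquad K\rho=\overline{T\rho}.
$$
A solution of (1) is a bounded function with $u=\mathcal A\bar u$. The operator $K$ is positive, with norm at most $1-e^{-\operatorname{diam}\Omega/\epsilon}<1$. Hence the solution exists and is unique.

Let $f(y,\eta,w)$ be the bounded solution of the flat Milne problem
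$$
\mu\,\partial_\eta f+f-\bar f=0,\qquad f(y,0,w)=g(y,w)\quad(\mu>0).
$$
Let $f_\infty(y)$ be its limit as $\eta\to\infty$ (see §2), and let $U_0$ be the harmonic function with boundary values $f_\infty$. Put
$$
\phi_0=\bar f,\qquad B_0=\phi_0-f_\infty,\qquad \mathscr U_0=\chi\,(f-f_\infty).
$$
Thus $\mathscr U_0$ is the classical layer. Our layer transports the flat Milne *density* along the true rays:
$$
\mathscr B^\epsilon(x,w)=e^{-\tau}\big(g(x_b,w)-U_0(x_b)\big)+\int_0^\tau e^{-t}B_0^\epsilon(x-\epsilon tw)\,dt. \tag{2}
$$

### 1.3. New results

**Theorem 1 (all domains, optimal rate).** We have $|\mathscr B^\epsilon|\le Ce^{-\eta/2}$ and
$$
\|u-U_0-\mathscr B^\epsilon\|_{L^\infty}+\|\bar u-U_0-B_0^\epsilon\|_{L^\infty}\le C(\Omega,\alpha)\,\epsilon\,\|g\|_{C^{1,\alpha}}.
$$
If $U_0$ is not constant, then $\|u-U_0-\mathscr B^\epsilon\|_{L^1}\ge c\epsilon$.

**Theorem 2 (higher orders).** In the smooth case there are harmonic functions $U_j\in C^\infty(\overline\Omega)$ and profiles $B_j$, independent of $\epsilon$, such that $\rho_N=\sum_{j=0}^N\epsilon^j(U_j+B_j^\epsilon)$ has the following properties.

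(a) If $\Omega$ is convex, not necessarily strictly, then for every $N$
$$
\|\bar u-\rho_N\|_{L^\infty}+\|u-\mathcal A\rho_N\|_{L^\infty}\le C_N\epsilon^{N+1}.
$$

(b) For every $\Omega$, with $\ell(s)=1+\log_+(1/s)$,
$$
|\bar u-\rho_1|\le C\epsilon^2\ell(\eta)+C\epsilon\, e^{-c\sqrt\delta/\epsilon}.
$$
If $u_1=\mathcal A\rho_1$ and $u_{n+1}=\mathcal A\bar u_n$, then $\|u-u_3\|_{L^\infty}\le C\epsilon^2$. On compact subsets of $\Omega$,
$$u=U_0+\epsilon(U_1-w\cdot\nabla U_0)+O(\epsilon^2).$$

(c) If $\Omega$ is not convex and $g=w\cdot\nu$ on $\Sigma$, then $\|\bar u-\rho_N\|_{L^\infty}\ge c\epsilon$ for each $N\ge1$. Thus convexity is necessary in (a).

Let $\tau_0=\eta/\mu$ for $\mu>0$, and $\tau_0=\infty$ otherwise. Put $J(y,w)=g(y,w)-\phi_0(y,0)$.

**Theorem 3 (accuracy of the classical layer).** Let $E=u-U_0-\mathscr U_0$.

(a) Uniformly in $\Omega\times\mathbb S$, $\;E=\chi J\,(e^{-\tau}-e^{-\tau_0})+O(\epsilon|\log\epsilon|)$.

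(b) For $1\le p<\infty$, $\;\|E\|_{L^p}\le C_p\,\epsilon^{\min(1,3/p)}$. If $U_0$ is not constant, then $\|E\|_{L^1}\ge c\epsilon$.

(c) If $J\cdot\mathrm{II}$ vanishes identically on $\Gamma_0$, then $\|E\|_{L^\infty}\to0$. Otherwise $\|E\|_{L^p}\ge c\,\epsilon^{3/p}$ for $1\le p\le\infty$. For $g=w\cdot\nu$ the second alternative holds in every domain.

So the $O(\epsilon)$ estimate of [BLP] holds in $L^p$ for all data exactly when $p\le3$.

Finally, the layer of [WG] itself attains the optimal rate beyond the disk. Let $d=2$, let $\kappa(y)>0$ be the curvature, and write $\mu=\sin\varphi$ and $\epsilon'=\epsilon\kappa(y)$. Let $\psi$ be the cutoff of [WG], equal to $1$ on $[0,\frac12]$ and to $0$ on $[\frac34,\infty)$. Consider
$$
\sin\varphi\,\partial_\eta f^\epsilon-\frac{\epsilon'\psi(\epsilon'\eta)}{1-\epsilon'\eta}\cos\varphi\,\partial_\varphi f^\epsilon+f^\epsilon-\bar f^\epsilon=0,\qquad f^\epsilon|_{\eta=0}=g(y,\cdot)\quad(\sin\varphi>0). \tag{3}
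$$
By [WG, §3], this problem has a unique solution converging exponentially to a constant $f^\epsilon_\infty(y)$. Moreover $|f^\epsilon-f^\epsilon_\infty|\le Ce^{-c\eta}$, uniformly in $\epsilon$ and $y$.

**Theorem 4.** If $d=2$, $\Sigma\in C^3$ and $\kappa>0$, then
$$
\sup_\Sigma|f^\epsilon_\infty-f_\infty|+\|u-U_0-\chi(f^\epsilon-f^\epsilon_\infty)\|_{L^\infty}\le C\epsilon .
$$

### 1.4. Method and credit

We expand the integral equation for $\bar u$, not the kinetic equation. A change of variables lets us expand it without differentiating any profile in $\eta$, so the grazing singularity does not obstruct the expansion. Non-convexity enters through one explicit term, carried by rays that leave $\Omega$ and re-enter it.

The integral equation and the half-line theory are classical; see [BSS] for the Milne problem. Demattè and Velázquez [DV] used supersolutions of this integral equation, and Fourier analysis on the half-line, to prove interior convergence in convex domains. Related boundary-layer estimates appear in [DFRV], and barriers are also used in [OW]. The sublayer of thickness $\epsilon^2$ in Theorem 2(b,c) is the analogue of one found formally by Sone [S] in rarefied gases.

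## 2. Stability and the half-line problem

Let $k(z)=e^{-|z|}/(|S^{d-1}|\,|z|^{d-1})$, so that
$$
\int k(z)F(z)\,dz=\int_{\mathbb S}\int_0^\infty e^{-t}F(tw)\,dt\,dw .
$$
We repeatedly use three elementary facts:

- $\delta$ is $1$-Lipschitz.
- The set $\{w:|\mu|\le r\}$ has measure at most $Cr$.
- Since $\eta\le\operatorname{diam}\Omega/\epsilon$, we have $e^{-c/\epsilon}\le C_N\epsilon^Ne^{-a\eta}$ for small $a>0$ and every $N$.

For every bounded $\rho$,
$$
(I-K)(\bar u-\rho)=\overline{\mathcal A\rho}-\rho,\qquad u-\mathcal A\rho=T(\bar u-\rho). \tag{4}
$$

**Lemma 5.** Fix $a>0$. If $\rho$ is bounded and $|\rho-K\rho|\le e^{-a\eta}$ in $\Omega$, then $|\rho|\le C_a$.

*Proof.* Write $x\in\Omega$ as $y+\delta(x)\nu$, where $y$ is any nearest boundary point and $\nu=\nu(y)$. Since $\delta(y-r_0\nu)=-r_0$, for all $Z\in\mathbb R^d$
$$
\delta(x-Z)\le|(\delta(x)+r_0)\nu-Z|-r_0\le\delta(x)-Z\cdot\nu+\frac{|Z|^2}{2r_0}.
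$$
Because $\int ke^{az_1}=\int k\cosh(az_1)>1$, we can choose $R,c>0$ with $\int_{|z|\le R}ke^{az_1}\ge1+2c$.

Put $W=e^{aR}-e^{-a\delta/\epsilon}$. Then $0<W\le e^{aR}$ in $\Omega$, and $W(x-\epsilon z)\ge0$ for $x\in\Omega$, $|z|\le R$. Hence, for small $\epsilon$,
$$
\begin{aligned}
KW(x)&\le\int_{|z|\le R}k(z)W(x-\epsilon z)\,dz+e^{aR}\int_{|z|>R}k\\
&\le e^{aR}-(1+2c)\,e^{-a\epsilon R^2/(2r_0)}e^{-a\eta}\le W(x)-ce^{-a\eta}.
\end{aligned}
$$
Therefore $|\rho|\le\sum_{n\ge0}K^ne^{-a\eta}\le W/c$. ∎

The flat analogue of $K$ is
$$
K_0\phi(\eta)=\int_{z_1<\eta}k(z)\phi(\eta-z_1)\,dz=\int_0^\infty k_1(\eta-\lambda)\phi(\lambda)\,d\lambda,
$$
where
$$
k_1(s)=\int_{w_1>0}e^{-|s|/w_1}\frac{dw}{w_1}\le C\ell(|s|)e^{-|s|}.
$$
Let $X_a$ be the space of Borel functions on $[0,\infty)$ with finite norm $\sup e^{a\eta}|q(\eta)|$.

**Lemma 6.** Let $0<b<a<1$ and $q\in X_a$. The equation $\phi-K_0\phi=q$ has a unique bounded solution, $\phi=\sum_nK_0^nq$. It has a limit $\phi_\infty$, and
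$$|\phi_\infty|+\|\phi-\phi_\infty\|_{X_b}\le C\|q\|_{X_a}.$$

*Proof.* Take $\|q\|_{X_a}\le1$. The barrier of Lemma 5 also works in a half-space. So the series converges and $|\phi|\le C$.

For uniqueness, let $V=1+\eta$. Then $V-K_0V=\int_{w_1>0}e^{-\eta/w_1}(1-w_1)\,dw>0$. A bounded solution of $\phi=K_0\phi$ is continuous, so $|\phi|/V$ attains its maximum $M$. If $M>0$, then $|\phi|\le MK_0V<MV$ everywhere, a contradiction.

For the decay, extend $\phi$ by zero to $\mathbb R$ and put $\tilde q=\phi-k_1*\phi$. Then $|\tilde q(\eta)|\le Ce^{-a|\eta|}$. Let hats denote two-sided Laplace transforms. For $|\operatorname{Re}s|<1$,
$$
\hat k_1(s)=\int\frac{dw}{1+sw_1},\qquad 1-\hat k_1(s)=-s^2\int\frac{w_1^2\,dw}{1-s^2w_1^2}.
$$
The last integral has positive real part. Thus the only zero of $1-\hat k_1$ in this strip is a double zero at $0$. Also $\hat k_1\to0$ as $|\operatorname{Im}s|\to\infty$, uniformly for $|\operatorname{Re}s|\le b$.

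On $\operatorname{Re}s=b$, the transform of the continuous function $k_1*\phi$ is $\hat k_1\hat{\tilde q}/(1-\hat k_1)$. By Plancherel and Cauchy–Schwarz, this expression has $L^1$ norm at most $C$ on both lines $\operatorname{Re}s=\pm b$. Inverting and shifting the contour gives
$$
k_1*\phi(\eta)=c_0+c_1\eta+O(e^{-b\eta}).
$$
Since $|\phi|\le C$, we get $c_1=0$ and $|c_0|\le C$. Finally $\phi=q+k_1*\phi$ on $[0,\infty)$. ∎

The Milne problem is equivalent to
$$
\phi_0-K_0\phi_0=q_0:=\int_{\mu>0}e^{-\eta/\mu}g(y,w)\,dw,\qquad f=e^{-\tau_0}g(y,w)+\int_0^{\tau_0}e^{-t}\phi_0(y,\eta-\mu t)\,dt. \tag{5}
$$
Choose locally orthogonal matrices $O(y)$, as smooth as $\nu$, with $O(y)e_1=\nu(y)$. The substitution $w=O(y)w'$ shows that $q_0\in C^{1,\alpha}(\Sigma;X_a)$. The solution map of Lemma 6 is bounded and linear, so
$$f_\infty\in C^{1,\alpha}(\Sigma),\qquad B_0\in C^{1,\alpha}(\Sigma;X_a)\quad\text{for all }a<1.$$
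By [GT, Theorems 8.33–8.34], $U_0\in C^{1,\alpha}(\overline\Omega)$. We extend it to a function in $C^1_c(\mathbb R^d)$. All these norms are at most $C\|g\|_{C^{1,\alpha}}$.

Since $\tau,\tau_0\ge\eta$, formulas (2) and (5) give
$$
|\mathscr B^\epsilon|+|\mathscr U_0|\le Ce^{-\eta/2}. \tag{6}
$$
Since $f$ and $\mu\partial_\eta f$ are bounded,
$$
|\phi_0(y,\eta+s)-\phi_0(y,\eta)|\le C\int\min\Big(1,\frac s{|\mu|}\Big)dw\le Cm(s),\qquad m(s):=s\log(e+1/s). \tag{7}
$$
The function $m$ is increasing.

## 3. Expansion of the integral operator

A *$C^n$ amplitude* is a Borel function $F(x,\lambda,w)$ on $\mathbb R^d\times\mathbb R\times\mathbb S$ that is $C^n$ in $(x,w)$, such that $F$ and each of these derivatives is uniformly $O(e^{-a\lambda_+})$ for every $a<1$. **No continuity in $\lambda$ is assumed.** For $x\in\Omega$ put
$$
\mathcal M_\epsilon F(x)=\int k(z)\,F\Big(x-\epsilon z,\frac{\delta(x-\epsilon z)}\epsilon,\frac z{|z|}\Big)dz .
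$$

**Lemma 7.** If $\Sigma$ and the amplitude $F$ are $C^\infty$, there are profiles $M_jF$ such that, for every $N$,
$$
\Big|\mathcal M_\epsilon F-\sum_{j=0}^N\epsilon^j(M_jF)^\epsilon\Big|\le C_N\epsilon^{N+1}e^{-\eta/8}\quad\text{in }\Omega .
$$
The first one is
$$M_0F(y,\eta)=\int k(z)F\big(y,\eta-z\cdot\nu(y),z/|z|\big)\,dz.$$
For $N=0$ the estimate holds if $\Sigma\in C^2$ and $F$ is a $C^1$ amplitude.

*Proof.* Every term is $O(e^{-\eta/2})$; for $M_jF$ this is shown below. This settles the region $\delta(x)>r_0/2$. So let $x=y+s\nu$ with $\nu=\nu(y)$ and $0\le s\le r_0/2$.

*Step 1: change of variables.* Define
$$
\Psi_x(Z)=Z+\big[\delta(x)-\delta(x-Z)-Z\cdot\nu\big]\nu .
$$
Then $\Psi_x(0)=0$, and $|D\Psi_x(Z)-I|\le C|Z|$ for $|Z|\le r_0$. By the inverse function theorem there is $r_1>0$, independent of $x$, such that $\Psi_x$ has a local inverse $\Phi_x$ on $\{|\Xi|\le r_1\}$. Its image contains $\{|Z|\le r_1/2\}$, and $|D\Phi_x(\Xi)-I|\le C|\Xi|\le\frac12$. By construction,
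$$
\delta(x-\Phi_x(\Xi))=\delta(x)-\Xi\cdot\nu. \tag{8}
$$
For $\omega\in\mathbb S$ and $0\le r\le r_1$, write $\Phi_x(r\omega)=rv$, where
$$
v=v(y,s,r,\omega)=\int_0^1D\Phi_x(\vartheta r\omega)\,\omega\,d\vartheta .
$$
Then $|v|\ge\frac12$, and $v=\omega$ at $r=0$. In the smooth case $v$ is smooth in all its variables.

The $z$ for which $\epsilon z$ lies outside the image of $\Phi_x$ contribute at most
$$
C\int_{r_1/2\epsilon}^\infty e^{-t}e^{-(\eta-t)/2}dt\le Ce^{-r_1/4\epsilon}e^{-\eta/2}.
$$
In the remaining integral substitute $\epsilon z=\Phi_x(\epsilon t\omega)$. By (8) it becomes
$$
\int_{\mathbb S}\int_0^{r_1/\epsilon}Q(\epsilon\eta,\epsilon t;\,y,t,\eta-t\omega\cdot\nu,\omega)\,dt\,d\omega, \tag{9}
$$
where
$$
Q(s,r;\,y,t,\lambda,\omega)=e^{-t|v|}\,|v|^{1-d}\det D\Phi_{y+s\nu}(r\omega)\;F\big(y+s\nu-rv,\lambda,v/|v|\big).
$$
For fixed $(y,\eta)$, the argument $\lambda=\eta-t\omega\cdot\nu$ in (9) does not depend on $\epsilon$.

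*Step 2: Taylor expansion.* Expand $Q$ in $(s,r)$ at $(0,0)$, with the other arguments fixed. Since $|v|\ge\frac12$ and $\lambda_+\ge\eta-t$, the derivatives of order $N+1$ are bounded by
$$C(1+t)^{N+1}e^{-t/2}e^{-(\eta-t)/4}.$$
The Taylor remainder therefore contributes at most
$$
C\epsilon^{N+1}\int_0^\infty(\eta+t)^{N+1}(1+t)^{N+1}e^{-(t+\eta)/4}dt\le C\epsilon^{N+1}e^{-\eta/8}.
$$
In the polynomial terms we may extend the $t$-integral to infinity, with an error of at most the same size. This gives the expansion, with
$$
M_jF(y,\eta)=\sum_{l+n=j}\frac{\eta^l}{l!\,n!}\int_{\mathbb S}\int_0^\infty t^n\,(\partial_s^l\partial_r^nQ)(0,0;\,y,t,\eta-t\omega\cdot\nu,\omega)\,dt\,d\omega .
$$

*Step 3: $M_jF$ is a profile.* Each integrand is a finite sum of terms of the form $e^{-t}t^i$, times a smooth function of $(y,\omega)$, times an $(x,w)$-derivative of $F$ at $(y,\lambda,\omega)$. After the substitution $\omega=O(y)\omega'$, the argument $\lambda=\eta-t\omega_1'$ is independent of $y$. We may thus differentiate in $y$ under the integral. Every derivative is $O((1+\eta)^je^{-a\eta})$ for all $a<1$, as required.

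*Step 4: low regularity.* If $\Sigma\in C^2$, we still have $|v-\omega|+|\det D\Phi_x(r\omega)-1|\le Cr$. For a $C^1$ amplitude this gives
$$|Q(s,r;\cdot)-Q(0,0;\cdot)|\le C(s+r)(1+t)e^{-t/2}e^{-\lambda_+/4},$$
which is all that Step 2 needs when $N=0$. ∎

The same substitution gives a bound that we need later. If $0\le\zeta(\lambda)\le Ce^{-a\lambda}$ on $(0,\infty)$, with $0<a\le\frac14$, then in $\Omega$
$$
K[\zeta(\delta/\epsilon)]\le C\int_0^\infty\ell(|\eta-\lambda|)\,e^{-|\eta-\lambda|/2}\zeta(\lambda)\,d\lambda+Ce^{-c/\epsilon}. \tag{10}
$$
Indeed, for $\delta(x)\le r_0/2$, take $F=\zeta(\lambda)1_{\lambda>0}$ in (9), and use $Q\le Ce^{-t/2}F$ and the bound on $k_1$. For $\delta(x)>r_0/2$, the left side is at most $Ce^{-a\eta}\le Ce^{-c/\epsilon}$.

**Lemma 8.** If $U\in C^{N+1}_c(\mathbb R^d)$ is harmonic in $\Omega$, then for $x\in\Omega$
$$
\Big|\int k(z)U(x-\epsilon z)\,dz-U(x)\Big|\le C\epsilon^{N+1}e^{-\eta/2}.
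$$

*Proof.* The spherical mean $\int U(x-\epsilon tw)\,dw$ equals $U(x)$ for $t<\eta$. For every $t$ it equals $U(x)+O((\epsilon t)^{N+1})$, because the Taylor polynomial of $U$ at $x$ is harmonic. Integrate against $e^{-t}dt$. ∎

## 4. Rays near the boundary

Put $h(t)=\delta(x-\epsilon tw)/\epsilon$ and $G=e^{-\tau}-e^{-\tau_0}$. Define the *shadow* of $x$ and its mass by
$$
\mathrm{Sh}_x=\{tw:\ t>\tau(x,w),\ x-\epsilon tw\in\Omega\},\qquad\sigma(x)=\int_{\mathrm{Sh}_x}k .
$$
If $\Omega$ is convex, the shadow is empty.

**Lemma 9.** There is $\Lambda$ such that the following hold whenever $0<\delta(x)\le r_0$.

(i) $|h(t)-(\eta-\mu t)|\le\Lambda\epsilon t^2$ for all $t\ge0$.

(ii) If $t$ lies strictly between $\tau$ and $\tau_0$, then $|\eta-\mu t|\le\Lambda\epsilon t^2$.

(iii) If $tw\in\mathrm{Sh}_x$, then $|\mu|\le\Lambda\epsilon t$ and $\max(\eta,h(t))\le\Lambda\epsilon t^2$.

(iv) $|G|\le C\min(1,\epsilon/|\mu|)$. For fixed $(y,w)$, $\int_0^{r_0/\epsilon}|G|\,d\eta\le C\epsilon$.

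*Proof.* We have $h(0)=\eta$, $h'(0)=-\mu$, and $|h''|\le C\epsilon$ on $[0,r_0/\epsilon]$.

(i) For $\epsilon t\le r_0$ use Taylor's formula. Otherwise the left side is at most $2t\le2\epsilon t^2/r_0$.

(ii) If $\tau_0<t<\tau$, then $\eta-\mu t<0<h(t)$, and (i) applies. If $\tau<t<\tau_0$, then (i) at time $\tau$ gives
$$0\le\eta/t-\mu\le\eta/\tau-\mu\le\Lambda\epsilon\tau\le\Lambda\epsilon t.$$

(iii) Suppose $\epsilon t\le r_0$. Since $h(0)>0$, $h(t)>0$ and $h(\tau)=0$, the function $h$ has a minimum at some $t_1\in(0,t)$, with $h(t_1)\le0$ and $h'(t_1)=0$. Taylor's formula at $t_1$ gives the claims. If $\epsilon t>r_0$, they follow from $|\mu|\le1$ and $\max(\eta,h(t))\le t$.

(iv) By (ii),
$$
|G|\le\int_0^\infty e^{-t}\,1_{\{|\eta-\mu t|\le\Lambda\epsilon t^2\}}\,dt .
$$
Integrating in $\eta$ gives the second bound. For the first, the times $t>|\mu|/(2\Lambda\epsilon)$ contribute at most $C\epsilon/|\mu|$. For smaller $t$, the constraint forces
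$$\mu>0,\qquad\tfrac23\tau_0\le t\le2\tau_0,\qquad|t-\tau_0|\le4\Lambda\epsilon\tau_0^2/\mu.$$
These times contribute at most $8\Lambda\epsilon\tau_0^2e^{-2\tau_0/3}/\mu\le C\epsilon/\mu$. ∎

By (iii), $\sigma\le C\epsilon\int_{\sqrt{\eta/\Lambda\epsilon}}^\infty te^{-t}dt$ when $\delta\le r_0$. Elsewhere $\sigma\le e^{-\eta}$. Since $\sqrt{\eta/\epsilon}=\sqrt\delta/\epsilon=\eta/\sqrt\delta$, there are $c,a>0$ such that, throughout $\Omega$,
$$
\sigma\le C\epsilon\,\theta,\qquad\theta:=e^{-c\sqrt{\eta/\epsilon}}\le e^{-2a\eta}. \tag{11}
$$

## 5. Proofs of Theorems 1 and 2

### 5.1. Construction and residual

Let $H_0=g$, $H_1=w\cdot\nabla_xg$, $H_j=0$ for $j\ge2$, and $H=H_0+\epsilon H_1$. Differentiating $e^{-t}g(x-\epsilon tw,w)$ in $t$ gives
$$
e^{-\tau}g(x_b,w)=\int_\tau^\infty e^{-t}H(x-\epsilon tw,w)\,dt .
$$
Hence we have the exact identity
$$
\overline{\mathcal A\rho}(x)=\int k(z)\,(\rho1_\Omega+H1_{\Omega^c})\Big(x-\epsilon z,\frac z{|z|}\Big)dz+S\rho(x), \tag{12}
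$$
where
$$
S\rho(x)=\int_{\mathrm{Sh}_x}k(z)\,(H-\rho)\Big(x-\epsilon z,\frac z{|z|}\Big)dz .
$$

In the smooth case we define $U_j$, $B_j$ and amplitudes $F_j$ recursively. Let $\phi_j(y,\cdot)$ be the bounded solution of
$$
\phi_j-K_0\phi_j=\int_{\mu>0}e^{-\eta/\mu}H_j(y,w)\,dw+\sum_{i=1}^jM_iF_{j-i}. \tag{13}
$$
The right side is a profile. By Lemma 6, $\phi_j(\cdot,\infty)$ is smooth and $B_j=\phi_j-\phi_j(\cdot,\infty)$ is a profile. Let $U_j$ be harmonic in $\Omega$ with boundary values $\phi_j(\cdot,\infty)$, extended to a function in $C_c^\infty(\mathbb R^d)$. Put
$$
F_j(x,\lambda,w)=\begin{cases}\chi(x)B_j(\pi(x),\lambda),&\lambda>0,\\ H_j(x,w)-U_j(x),&\lambda\le0.\end{cases}
$$
This is a $C^\infty$ amplitude, so the recursion continues. For $j=0$, (13) is (5). Under the standing assumptions alone, the step $j=0$ still works and gives a $C^1$ amplitude $F_0$.

The formula for $M_0$ gives
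$$M_0F_j=K_0\phi_j-U_j(y)+\int_{\mu>0}e^{-\eta/\mu}H_j\,dw.$$
So (13) says exactly that
$$
B_j=\sum_{i=0}^jM_iF_{j-i}. \tag{14}
$$
For $N\ge1$,
$$
\rho_N1_\Omega+H1_{\Omega^c}=\sum_{j=0}^N\epsilon^j\big[U_j(x)+F_j(x,\delta(x)/\epsilon,w)\big].
$$
For $N=0$ there is an additional term $\epsilon H_11_{\Omega^c}$, which contributes $O(\epsilon e^{-\eta})$ to (12).

Insert this into (12). Apply Lemma 8 to $U_j$ and Lemma 7, to order $N-j$, to $F_j$. By (14) and (11),
$$
\overline{\mathcal A\rho_N}-\rho_N=R_N+S\rho_N,\qquad|R_N|\le C_N\epsilon^{N+1}e^{-\eta/8},\qquad|S\rho_N|\le C_N\epsilon\,\theta. \tag{15}
$$
For $N=0$ this needs only the standing assumptions, and the constants are at most $C\|g\|_{C^{1,\alpha}}$.

### 5.2. Proof of Theorem 1

By (4), (11), (15) and Lemma 5, both $\bar u-\rho_0$ and $u-\mathcal A\rho_0$ are bounded by $C\epsilon\|g\|_{C^{1,\alpha}}$. Integration by parts gives
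$$
\mathcal A\rho_0-U_0-\mathscr B^\epsilon=e^{-\tau}U_0(x_b)+TU_0-U_0(x)=-\epsilon\int_0^\tau e^{-t}\,w\cdot\nabla U_0(x-\epsilon tw)\,dt,
$$
which obeys the same bound. Together with (6), this proves the upper bounds.

If $U_0$ is not constant, choose $\zeta\in C_c^\infty(\Omega)$ and $i$ with $\int U_0\,\partial_i\zeta\ne0$. Testing (1) against $w_i\zeta$ gives
$$
\iint(u-U_0)w_i\zeta=\epsilon\iint u\,w_i\,w\cdot\nabla\zeta=\frac\epsilon d\int U_0\,\partial_i\zeta+O(\epsilon^2).
$$
By (6), both layers are exponentially small on $\operatorname{supp}\zeta$. This proves the $L^1$ lower bounds in Theorem 1 and Theorem 3(b). ∎

### 5.3. Proof of Theorem 2

**(a)** Here $S=0$. Apply (4), (15) and Lemma 5.

**(b)** In this part $a\in(0,\frac14]$ may decrease from line to line. Let $P(\lambda)=(1+\lambda/\epsilon)^{-2}$. By (11), $\theta\le CP(\eta)e^{-a\eta}$. We claim that
$$
\int_0^\infty\ell(|\eta-\lambda|)P(\lambda)\,d\lambda\le C\epsilon\,\ell(\eta).
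$$
Where $|\lambda-\eta|\ge\eta/2$, use $\ell(|\eta-\lambda|)\le C\ell(\eta)$ and $\int P=\epsilon$. Elsewhere use $P\le2\epsilon/\eta$ and $\int_0^{\eta/2}\ell\le C\eta\,\ell(\eta)$. This proves the claim.

Now (10), together with the trivial bound $K\theta\le Ce^{-a\eta}$, gives
$$
K\theta\le C\min(1,\epsilon\ell(\eta))\,e^{-a\eta}.
$$
Apply (10) once more. Since $\ell-1\in L^2$ and $\ell(|s|)e^{-|s|/4}\in L^1\cap L^2$, we get
$$K^2\theta\le C\epsilon e^{-a\eta}.$$

Write $\xi=S\rho_1$. By (4) and (15),
$$
(I-K)(\bar u-\rho_1-\xi-K\xi)=R_1+K^2\xi=O(\epsilon^2e^{-a\eta}).
$$
Lemma 5 yields
$$\bar u-\rho_1=\xi+K\xi+O(\epsilon^2),$$
which gives the pointwise bound. It also gives $K^2(\bar u-\rho_1)=O(\epsilon^2)$. By (4), $u-u_3=TK^2(\bar u-\rho_1)=O(\epsilon^2)$.

Finally, $\bar u$ is uniformly bounded and equals $U_0+\epsilon U_1+O(\epsilon^2)$ on compact subsets. Taylor expansion in $u=\mathcal A\bar u$ gives the interior formula.

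**(c)** For $g=w\cdot\nu$, the series in Lemma 6 gives
$$
\phi_0(y,0)\ge q_0(y,0)=\int\mu_+\,dw>0. \tag{16}
$$
Let $\delta(x)\le r_0/2$ and $tw\in\mathrm{Sh}_x$. Then $\eta\le t$, so $|x-\epsilon tw-y|\le2\epsilon t$. By Lemma 9(iii) and (7),
$$
(H-\rho_N)(x-\epsilon tw,w)=-\phi_0(y,0)+O\big(\sqrt\epsilon\,(1+t)^2\big).
$$
For each $t$, the directions in the shadow have measure at most $C\epsilon t$. Hence
$$
S\rho_N(x)=-\phi_0(y,0)\,\sigma(x)+O(\epsilon^{3/2}).
$$

A bounded connected smooth domain with $\mathrm{II}\ge0$ is convex. So there is $(y_0,w_0)\in\Gamma_0$ with $\gamma:=-\mathrm{II}(y_0,w_0)>0$. Take $(y,w)$ near $(y_0,w_0)$ with
$$0<\eta<\gamma\epsilon,\qquad2\gamma\epsilon<\mu<3\gamma\epsilon.$$
Then $\gamma\epsilon/2\le h''\le2\gamma\epsilon$ on $[0,13]$. Consequently
$$
h(1)\le\eta-\mu+\gamma\epsilon<0,\qquad h(t)>\gamma\epsilon\,(t^2/4-3t)\ge0\quad(12\le t\le13).
$$
Thus $tw\in\mathrm{Sh}_x$ for $12\le t\le13$, and $\sigma\ge c\epsilon$ on a nonempty open set. By (4) and (15),
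$$2\|\bar u-\rho_N\|_{L^\infty}\ge\|S\rho_N\|_{L^\infty}-C\epsilon^2\ge c\epsilon.\qquad∎$$

## 6. Proof of Theorem 3

**(a)** Let $\delta(x)\le r_0/2$, and put $\beta(\lambda)=B_0(y,\lambda)-B_0(y,0)$. We have $|x_b-y|\le2\epsilon\tau$. Also $x'\mapsto\chi(x')B_0(\pi(x'),\lambda)$ is Lipschitz, uniformly in $\lambda$. Freezing these variables in (2) gives
$$
\mathscr B^\epsilon=B_0(y,0)+Je^{-\tau}+\int_0^\tau e^{-t}\beta(h(t))\,dt+O(\epsilon). \tag{17}
$$
By (5),
$$
\mathscr U_0=B_0(y,0)+Je^{-\tau_0}+\int_0^{\tau_0}e^{-t}\beta(\eta-\mu t)\,dt .
$$
For $t<\min(\tau,\tau_0)$, the two arguments of $\beta$ differ by at most $\Lambda\epsilon t^2$. For $t$ between $\tau$ and $\tau_0$ only one integrand is present, and its argument is at most $2\Lambda\epsilon t^2$ by Lemma 9(i,ii). By (7) and $\beta(0)=0$, the two integrals differ by at most
$$C\int_0^\infty e^{-t}m(2\Lambda\epsilon t^2)\,dt\le C\epsilon|\log\epsilon|.$$
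Using also (6) and $|G|\le e^{-\eta}$, we obtain throughout $\Omega\times\mathbb S$
$$
|\mathscr B^\epsilon-\mathscr U_0-\chi JG|\le C\min\big(\epsilon|\log\epsilon|,\,e^{-\eta/2}\big). \tag{18}
$$
Theorem 1 now gives (a).

**(b)** The right side of (18) is at most $C(\epsilon|\log\epsilon|)^{1-1/(2p)}e^{-\eta/(4p)}$. Its $L^p$ norm is at most $C_p(\epsilon|\log\epsilon|)^{1-1/(2p)}\epsilon^{1/p}=o(\epsilon)$.

Near the boundary, $dx$ is comparable to $\epsilon\,d\eta\,dy$. For $p\ge3$, Lemma 9(iv) gives
$$
\|\chi G\|_{L^p}^p\le C\epsilon\cdot\epsilon\int_{\mathbb S}\min(1,\epsilon/|\mu|)^{p-1}dw\le C\epsilon^3 .
$$
This proves (b) for $p\ge3$. The case $p<3$ follows by Hölder's inequality.

**(c)** Suppose that $J(y_0,w_0)\ne0$ and $\gamma:=\mathrm{II}(y_0,w_0)\ne0$ at a point of $\Gamma_0$. Restrict $(y,w)$ to a small neighborhood of that point.

- If $\gamma>0$, take $\eta$ and $-\mu$ in $(0,\gamma\epsilon/8)$. Then $\tau_0=\infty$. Since $h''\le-\gamma\epsilon/2$ on $[0,1]$, we have $h(1)<0$, so $\tau<1$.
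- If $\gamma<0$, take $\eta$ and $\mu$ in $(|\gamma|\epsilon/4,|\gamma|\epsilon/2)$. Then $\tau_0\le2$. For $t\le c/\epsilon$ we have $h''\ge|\gamma|\epsilon/2$, and so $h(t)\ge\eta-\mu^2/(|\gamma|\epsilon)>0$. Thus $\tau\ge c/\epsilon$.

In both cases $|JG|\ge c$ on a set of measure at least $c\epsilon^3$: it has thickness of order $\epsilon^2$ in $x$ and of order $\epsilon$ in $w$. By (a), $\|E\|_{L^p}\ge c\epsilon^{3/p}$.

Now suppose that $J\cdot\mathrm{II}\equiv0$ on $\Gamma_0$, but $|\chi JG|\ge c$ at points $(x_n,w_n)$ with $\epsilon_n\to0$. Then $\eta_n$ is bounded, and $\mu_n\to0$ by Lemma 9(iv). A subsequence therefore converges to some $(y,w)\in\Gamma_0$ with $J(y,w)\ne0$. Hence $\mathrm{II}$ vanishes near $(y,w)$.

A quadratic form that vanishes on an open cone is zero, so $\Sigma$ is flat near $y$. Then $h(t)=\eta_n-\mu_nt$ for $t\le c/\epsilon_n$, and $|G|\le e^{-c/\epsilon_n}$, a contradiction. By (a), $\|E\|_{L^\infty}\to0$.

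Finally, for $g=w\cdot\nu$, (16) gives $J<0$ on all of $\Gamma_0$. Also $\mathrm{II}>0$ at any point where $\Sigma$ touches an enclosing sphere. ∎

## 7. Proof of Theorem 4

Fix $y\in\Sigma$. Let $\Omega_*$ be the osculating disk at $y$; its radius is $1/\kappa(y)\ge3r_0$. Give it the rotation-invariant boundary data that equal $g(y,\cdot)$ at $y$. Stars denote objects associated with $\Omega_*$. Its Milne solution at $y$ is $f(y,\cdot,\cdot)$, and its harmonic term is the constant $f_\infty(y)$.

*Step 1: the disk.* Theorem 1 gives
$$u_*=f_\infty(y)+\mathscr B^\epsilon_*+O(\epsilon).$$
This is uniform in $y$, by rescaling to the unit disk. A change of cutoff produces only exponentially small errors.

Where $\psi=1$, equation (3) is exactly (1) for rotation-invariant functions on $\Omega_*\times\mathbb S$. So $f^\epsilon_\infty+\chi_*(f^\epsilon-f^\epsilon_\infty)$ has the same boundary data as $u_*$ and solves (1) up to a source $O(e^{-c/\epsilon})$. By (4) and Lemma 5, it differs from $u_*$ by $O(\epsilon)$.

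Comparing these two approximations, first near the center and then everywhere, gives
$$
f^\epsilon_\infty(y)=f_\infty(y)+O(\epsilon),\qquad\chi_*(f^\epsilon-f^\epsilon_\infty)=\mathscr B_*^\epsilon+O(\epsilon).
$$
By Theorem 1 and the exponential decay of the layers, it remains to show that $\mathscr B^\epsilon-\mathscr B^\epsilon_*=O(\epsilon)$ at $x=y+\epsilon\eta\nu$ for $\epsilon\eta\le r_0/2$.

*Step 2: comparison of rays.* The functions $\delta$ and $\delta_*$ are $C^3$ near $x$, with the same value, gradient and Hessian at $x$. As in Lemma 9(i),
$$|h(t)-h_*(t)|\le C\epsilon^2t^3\qquad(t\ge0).$$
We claim that
$$
|e^{-\tau}-e^{-\tau_*}|\le C\epsilon. \tag{19}
$$
For $|\mu|\ge\frac12$ this follows from Lemma 9(iv), applied in both domains. It is trivial if $\min(\tau,\tau_*)>|\log\epsilon|$.

In the remaining case assume $\tau\le\tau_*$; the other order is symmetric. Since $\kappa>0$ and $|\mu|<\frac12$, both $h''$ and $h_*''$ are at most $-c\epsilon$ on $[0,2|\log\epsilon|]$. On this interval
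$$
\Big(\frac{h_*(t)}t\Big)'=\frac1{t^2}\Big(-\eta+\int_0^ts\,h_*''(s)\,ds\Big)\le-\frac{c\epsilon}2 .
$$
Since $h_*(\tau)/\tau\le C\epsilon^2\tau^2$, it follows that $\tau_*\le\tau+C\epsilon\tau^2$. This proves (19).

Finally, apply (17) in both domains. By (7) and (19),
$$
|\mathscr B^\epsilon-\mathscr B^\epsilon_*|\le C|e^{-\tau}-e^{-\tau_*}|+C\int_0^\infty e^{-t}m(C\epsilon^2t^3)\,dt+C\epsilon\le C\epsilon.\qquad∎
$$
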